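\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{claim}{Claim}
\newtheorem*{claim1}{Claim 1}
\newtheorem*{claim2}{Claim 2}
\newtheorem*{claim3}{Claim 3}
\newtheorem*{claim4}{Claim 4}

\newcommand{\U}{\mathcal U}
\newcommand{\LC}{\mathcal L}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\Qp}{\mathbb Q_p}

\title{Tetrahedra, rational charts and groups definable in PRC fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every group definable in a formally real bounded PRC field is definably isomorphic to a multi-semialgebraic group, with finitely many charts in a single algebraic group. We do not assume that f-generic types exist, and we neither pass to a subgroup nor divide by a finite kernel. The same holds in bounded P$p$C fields with a $p$-adic valuation. In a bounded PAC field of characteristic zero, every definable group embeds with finite index in the rational points of an algebraic group. As an application we prove the conjecture that $p$-adic Nash groups are algebraic up to finite factors.
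\end{abstract}

\section{Introduction}

The subject of this paper is the structure of arbitrary groups definable in bounded pseudo real closed (PRC) fields. The argument has a geometric half and a model theoretic half, and it ends with an application to $\Qp$.

Hrushovski and Pillay \cite{HP} proved that a group definable in a pseudofinite field is virtually isogenous to the rational points of an algebraic group, and that a group definable in $\mathbb R$ or $\Qp$ is locally isomorphic to such a group. Montenegro, Onshuus and Simon \cite[Theorem 6.2]{MOS} treated bounded PRC fields. They showed that if $G$ has strong f-generics then, after passing to a finite index subgroup and dividing by a finite central subgroup, $G$ embeds with finite index in a multi-semialgebraic group whose charts come from an algebraic group. The hypothesis is needed for their stabilizer theorem, and it already fails for $SL_2$ over a real closed field. Related work of Barriga \cite{Ba} and Wang \cite{Wa} also assumes definable compactness or definable amenability.

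We remove the hypothesis, both finite indices and the finite kernel. Theorem \ref{th_main} says that, as soon as the field has an order, \emph{every definable group is definably isomorphic to a multi-semialgebraic group}. More precisely, $G$ has a finite atlas of quantifier-free definable open subsets of $H(M)$, for one algebraic group $H$, in which the transition maps are piecewise translations and the group law is piecewise that of $H$, twisted by automorphisms. Moreover a finite index subgroup of $G$ has a definable finite-to-one map to $H(M)$ which is a homomorphism up to finitely many central errors. The proof also covers bounded pseudo $p$-adically closed (P$p$C) fields, an extension proposed at the end of \cite{MOS}.

A PRC field with no order is pseudo algebraically closed (PAC). In that case Theorem \ref{th_pac} embeds $G$ itself, with finite index, in the rational points of an algebraic group. For pseudofinite fields of characteristic zero this removes the finite kernel from the theorem of \cite{HP}. In positive characteristic it cannot be removed.

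Theorem \ref{th_padic} says that a group definable in $\Qp$ has a finite index subgroup which, modulo a finite normal subgroup, is an open subgroup of a $p$-adic algebraic group. This is Conjecture 1.3 in the paper of Pillay, Yao and Zhang \cite{PYZ}. Johnson and Yao \cite{JY} had proved it for definably amenable groups.

Section \ref{STetra} contains the geometry and uses no model theory beyond algebraically closed fields. Section \ref{SFields} collects what we need about the fields. In Section \ref{SGeneric} we study generic points of a definable group, and in Section \ref{STheorem} we prove the three theorems.

Here is an outline of the proof. Three independent generics of $G$ and their quotients label the six edges of a tetrahedron. Using the vanishing of $\pi_2$ for Lie groups, we show that the field generated by three of the faces is a regular extension of the field generated by the edges of the fourth. So an embedding of those three edges extends to the three faces, and associativity forces it to respect the group law on the fourth. It follows that each generic $x$ carries a canonical field $D(x)$, on which the group law is rational and depends only on quantifier-free types. Compactness replaces $D(x)$ by a finitely generated field, and the arguments of Weil and Pillay then give the atlas. No ideals, measures or stabilizers are used.

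\section{Tetrahedra in algebraic groups}\label{STetra}

In this section $k$ is an algebraically closed field of characteristic zero and $H$ is a connected algebraic group over $k$. We use the following classical results; see \cite{SGA} for the first two.

\begin{fact}\label{f_cover}
\begin{enumerate}
\item A finite extension of the function field of a smooth $k$-variety which is unramified at every prime divisor comes from a finite \'etale cover.
\item Finite \'etale covers of smooth $k$-varieties are unchanged by extending $k$ to a larger algebraically closed field, and the \'etale fundamental group commutes with products. Over $\mathbb C$ these covers are the finite topological covers.
\item The connected finite \'etale covers of $H$ are the isogenies $H'\to H$ with $H'$ connected.
\item If $k=\mathbb C$, then $\pi_1(H)$ is finitely generated abelian and $\pi_2(H)=0$.
\end{enumerate}
\end{fact}

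The claim inside the next proof is a case of Brown's formula for the second homotopy group of a union \cite{Br}.

\begin{lem}\label{l_commute}
Let $Z_0,Z_1\subseteq H$ be divisors with no common component. Let $Y/k(H)$ be a finite Galois extension, unramified outside $Z_0\cup Z_1$, in which all inertia groups over $Z_0$ commute with all inertia groups over $Z_1$. Then $Y\subseteq Y_0Y_1$, where $Y_i/k(H)$ is finite and unramified outside $Z_i$.
\end{lem}

\begin{proof}
By Fact \ref{f_cover} we may take $k=\mathbb C$. Put $X_i=H\setminus Z_i$, $C=X_0\cap X_1$, $X=X_0\cup X_1$ and $\pi=\pi_1(C)$. Let $N_i$ be the normal subgroup of $\pi$ generated by the small loops around $Z_i$. Then $\pi_1(X_0)=\pi/N_1$ and $\pi_1(X_1)=\pi/N_0$. The complement of $X$ has real codimension at least $4$, so $\pi/N_0N_1=\pi_1(X)=\pi_1(H)$ and $\pi_2(X)=0$.

\begin{claim} $N_0\cap N_1=[N_0,N_1]$.\end{claim}

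\begin{proof}
Let $\tilde X$ be the universal cover of $X$, so $H_2(\tilde X)=0$. The preimages $\tilde C,\tilde X_0,\tilde X_1$ are connected, with fundamental groups $P=N_0N_1$, $P/N_1$ and $P/N_0$. By Mayer--Vietoris, the map $H_m(\tilde C)\to H_m(\tilde X_0)\oplus H_m(\tilde X_1)$ is injective for $m=1$ and surjective for $m=2$. Since $H_2$ of a connected space maps onto $H_2$ of its fundamental group, the same holds for $H_m(P)\to H_m(P/N_1)\oplus H_m(P/N_0)$.

Put $\bar P=P/[N_0,N_1]$ and $Z=(N_0\cap N_1)/[N_0,N_1]$. Then $Z$ is central in $\bar P$ and $\bar P/Z=P/N_1\times P/N_0$. Consider the exact sequence
\[H_2(\bar P)\to H_2(\bar P/Z)\to Z\to H_1(\bar P)\to H_1(\bar P/Z).\]
The last map is injective by the case $m=1$. By the K\"unneth formula, $H_2(\bar P/Z)$ is an extension of $H_2(P/N_1)\oplus H_2(P/N_0)$ by $H_1(P/N_1)\otimes H_1(P/N_0)$. The tensor product is generated by the tori attached to pairs in $N_0\times N_1$, and these pairs already commute in $\bar P$. With the case $m=2$, this shows that the first map is surjective. So $Z=0$.
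\end{proof}

The map $\pi\to\Gal(Y/k(H))$ kills $[N_0,N_1]$, so it factors through the image $B$ of $\pi$ in $\Delta=\pi_1(X_0)\times\pi_1(X_1)$. This image is the fiber product over the abelian group $\pi_1(H)$, so $B$ is normal and $\Delta/B\cong\pi_1(H)$. As $B$ is finitely generated, the kernel of $B\to\Gal(Y/k(H))$ contains a characteristic subgroup $B'$ of finite index in $B$. The group $\Delta/B'$ is finitely generated and finite-by-abelian, hence residually finite. So there are finite index subgroups $\Delta_i\leq\pi_1(X_i)$ with $(\Delta_0\times\Delta_1)\cap B\subseteq B'$. The corresponding covers give $Y_0$ and $Y_1$.
\end{proof}

\begin{defi}\label{d_tetra}
A \emph{tetrahedron} in $H$ is a family $(h_{ij})_{0\leq i,j\leq3}$ such that $h_{ij}h_{jl}=h_{il}$ for all $i,j,l$, and $h_{01},h_{02},h_{03}$ are independent generics over $k$. For distinct $i,j,l$ put
\[K_{ij}=k(h_{ij})^{\alg},\qquad K_{ijl}=k(h_{ij},h_{jl})^{\alg},\]
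and let $K^u_{ij}$ be the largest extension of $k(h_{ij})$ which is unramified over $H$.
\end{defi}

Permuting the indices of a tetrahedron gives a tetrahedron. The field $K^u_{ij}$ is generated by the preimages of $h_{ij}$ under isogenies. Hence $K^u_{ij}=K^u_{ji}$ and $K^u_{il}\subseteq K^u_{ij}K^u_{jl}$.

\begin{prop}\label{p_tetra}
For any tetrahedron in $H$:
\begin{enumerate}
\item $K_{01}\cap K_{03}K_{13}=K^u_{01}$;
\item $K_{012}\cap K_{03}K_{13}K_{23}=K^u_{01}K^u_{12}$;
\item $K_{012}\cap K_{013}K_{123}=K_{01}K_{12}$;
\item $K_{012}\cap K_{013}K_{023}K_{123}=K_{01}K_{02}K_{12}$.
\end{enumerate}
\end{prop}

Item (3) is the usual amalgamation property of algebraically closed fields, used for instance in \cite{CH}. Item (4) is the one that matters. It is analogous to the higher amalgamation properties of \cite{Hr12}, but its proof needs characteristic zero.

\begin{proof}
The inclusions from right to left are clear. Put $y_i=h_{3i}$, so that $y_0,y_1,y_2$ are independent generics and $h_{ij}=y_i^{-1}y_j$. We will use that, if a valuation is trivial on a subfield, then its inertia groups fix the algebraic closure of that subfield.

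(2) The map $H^3\to H^2$ sending $(y_0,y_1,y_2)$ to $(h_{01},h_{12})$ is a trivial bundle with fiber $H$. The preimage of a prime divisor of $H^2$ is thus a prime divisor, of multiplicity one. It is invariant under diagonal left translations, so it dominates each factor of $H^3$. Therefore $K_{03}K_{13}K_{23}$ is unramified along it. So the left-hand side of (2) is unramified over $H^2$, and Fact \ref{f_cover} puts it inside $K^u_{01}K^u_{12}$. The proof of (1) is the same, with $H^2\to H$.

(3) Let $u\in K_{012}$ be a rational function of tuples algebraic over $k(h_{01},h_{13})$ and $k(h_{12},h_{13})$. With the equations made explicit, this is a constructible condition on $h_{13}$ over $K_{012}$. As $h_{13}$ is generic over $K_{012}$, some point of $H(k)$ satisfies it too. So $u\in K_{01}K_{12}$.

(4) Let $\Omega=K_{012}(y_0)^{\alg}$ and $\Pi=\Gal(\Omega/K_{012}(y_0))$. In what follows $\{i,j,l\}=\{0,1,2\}$. By independence, $\Pi$ restricts onto $\Gal(K_{i3}/k(y_i))$ and onto $\Gal(K_{ij3}/K_{ij}(y_i))$. Each $y_i$ identifies $K_{012}(y_0)$ with the function field of $H$ over $K_{012}$. These identifications differ by translations, so they have the same prime divisors, which we view as valuations. For an algebraically closed $k'$ with $k\subseteq k'\subseteq K_{012}$, a prime divisor is nontrivial on $k'(y_i)$ exactly when it is defined over $k'$ in the coordinate $y_i$. In that case its inertia groups restrict onto the corresponding inertia groups of $k'(y_i)$.

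Say that a prime divisor has \emph{type $i$} if it is nontrivial on $k(y_i)$. Say that it has \emph{type $ij$} if it is nontrivial on $K_{ij}(y_i)=K_{ij}(y_j)$ and has neither type $i$ nor type $j$. No divisor has both types $i$ and $j$, since a generic translate of a divisor over $k$ is not defined over $k$. A divisor which is nontrivial on both $K_{ij}(y_i)$ and $K_{il}(y_i)$ has type $i$, since $K_{ij}\cap K_{il}=k$. Let $N_i$ and $N_{ij}$ be the closed normal subgroups of $\Pi$ generated by the inertia groups of the respective types. We obtain:
\begin{itemize}
\item[(a)] $N_i$ fixes $K_{jl3}$, and restricts onto $\Gal(K_{i3}/K^u_{i3})$;
\item[(b)] $N_{ij}$ fixes $K_{il3}$ and $K_{jl3}$.
\end{itemize}

Take $\sigma\in\Gal(K_{012}/K_{01}K_{02}K_{12})$. It suffices to extend $\sigma$ to an automorphism of $\Omega$ fixing $K_{013}K_{023}K_{123}$. Start with an extension fixing $y_0$. We are free to multiply it by elements of $\Pi$, so we may assume that it fixes $K_{03}$. It then fixes $K^u_{13}\subseteq K_{01}K_{03}$ and $K^u_{23}\subseteq K_{02}K_{03}$. By (a), after multiplying by elements of $N_1$ and $N_2$, it fixes $K_{03}K_{13}K_{23}$.

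Let $N$ be the closed subgroup generated by $N_{01}$ and $[N_0,N_1]$. By (a) and (b), $N$ fixes $K_{023}$ and $K_{123}$. Let $Y\subseteq K_{013}$ be a finite Galois extension of $K_{01}(y_0)$ fixed by $N$. It ramifies only along divisors of types $0$ and $1$, and Lemma \ref{l_commute} applies to it over $K_{01}$. The resulting $Y_i$ is unramified outside a divisor defined over $k$ in the coordinate $y_i$, so $Y_i\subseteq K_{01}K_{i3}$ by Fact \ref{f_cover}(2). Hence $\sigma$ fixes $Y$. By Galois theory, $\sigma$ agrees on $K_{013}$ with an element of $N$. We can therefore make $\sigma$ fix $K_{013}$ without changing it on $K_{023}$ or $K_{123}$. Doing the same for the other two faces finishes the proof.
\end{proof}

\section{PRC and P$p$C fields}\label{SFields}

The lemmas of this section are essentially known; see \cite{Mon}, \cite{MOS} and \cite{MR}. We prove them in order to treat all our fields at once.

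\subsection{Preliminaries}

Fix $n\geq0$. For $1\leq i\leq n$ let $T_i$ be either the theory of real closed fields in the language $\LC_i$ of ordered rings, or the theory of some $\Qp$ in Macintyre's language $\LC_i$. Each $T_i$ eliminates quantifiers, and in its models the definable closure of a subfield is its relative algebraic closure. Let $\LC$ be the union of the ring language and the $\LC_i$, which share only the ring symbols.

\begin{defi}
Let $M$ be an $\LC$-structure which is a field of characteristic zero, and which for each $i$ is an $\LC_i$-substructure of a model $M^{(i)}$ of $T_i$ algebraic over $M$. We call $M$ \emph{admissible} if:
\begin{description}
\item[(B)] $M$ is bounded: it has finitely many extensions of each degree;
\item[(A)] for every smooth geometrically irreducible variety $V$ over $M$ and all nonempty open sets $O_i\subseteq V(M^{(i)})$, some point of $V(M)$ lies in every $O_i$.
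\end{description}
\end{defi}

\begin{fact}[\cite{Mon}; see also {\cite[Section 3]{MR}}]
A bounded PRC field has finitely many orders, and equipped with all of them it is admissible. A bounded P$p$C field has finitely many $p$-adic valuations, and equipped with the Macintyre predicates of the corresponding $p$-adic closures it is admissible.
\end{fact}

Real closed and $p$-adically closed fields are admissible with $n=1$. For $n=0$ the admissible fields are the bounded PAC fields of characteristic zero. Admissibility is preserved by elementary equivalence, because $T_i$ eliminates quantifiers and every element of $M^{(i)}$ is definable over $M$.

Fix an admissible $M$, a monster model $\U\succ M$, and a small $E$ of infinite transcendence degree with $M\preceq E\prec\U$. Put $k=E^{\alg}$. The extension $\U/E$ is regular, and (B) gives $\U^{\alg}=\U k$. From now on a \emph{subfield} is a small subfield of $\U$ containing $E$, and an \emph{embedding} is an $\LC$-embedding of a subfield into $\U$ over $E$. Independence is algebraic independence, over $E$ unless we say otherwise. Independent subfields are linearly disjoint over $E$. We write $A(a)$ for the relative algebraic closure of $E(a)$ in $\U$.

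For a subfield $B$ we have $Bk=B\otimes_Ek$. So $B\mapsto Bk$ preserves intersections and composita, and $Bk\cap\U=B$. A subfield $B$ is relatively algebraically closed in $\U$ if and only if $Bk$ is algebraically closed. Indeed, if it is relatively algebraically closed, then the isomorphism $\Gal(\U)\to\Gal(E)$ factors through a surjection onto $\Gal(B)$.

\begin{lem}\label{l_ext}
\begin{enumerate}
\item Let $B\subseteq F$ be subfields, with $B$ relatively algebraically closed in $F$. Every embedding $\sigma$ of $B$ extends to $F$. The image of $F$ can be taken independent over $\sigma B$ from any given small set.
\item An embedding of a relatively algebraically closed subfield of $\U$ is elementary, and its image is relatively algebraically closed.
\item The model theoretic algebraic closure of $Ea$ is $A(a)$, and dimension is definable in families.
\end{enumerate}
\end{lem}

\begin{proof}
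(1) Let $a$ be a finite tuple from $F$ satisfying quantifier-free $\LC_i(B)$-formulas $\varphi_i$. The smooth part $V$ of its locus over $B$ is geometrically irreducible. As $a$ is generic in $V$, each $\varphi_i$ holds near $a$ in $V(\U^{(i)})$. By quantifier elimination, $\varphi_i^\sigma$ has nonempty interior in $V^\sigma(\U^{(i)})$. Nonempty open sets are Zariski dense, so (A) gives a point of $V^\sigma(\U)$ satisfying every $\varphi_i^\sigma$ and avoiding any given proper subvariety. Now apply compactness.

(2) If $Bk$ is algebraically closed, so is $(\sigma B)k\cong Bk$. By (1), embeddings of such subfields therefore form a back-and-forth system.

(3) By (1) and (2), an element outside $A(a)$ has infinitely many conjugates over $A(a)$. It remains to eliminate $\exists^\infty$, which we do as in \cite{JYe}. If $X\subseteq\U$ is infinite and definable, then for dimension reasons no map $(x,y)\mapsto x+ty$ is injective on $X^2$. So $X$ is infinite if and only if every $t\in\U$ is a quotient of two differences of elements of $X$.
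\end{proof}

\subsection{The multi-topology}

For a variety $V$, the \emph{multi-topology} on $V(\U)$ is generated by the traces of the open subsets of the $V(\U^{(i)})$. If $n=0$ we use the Zariski topology. Suppose that $V$ is smooth and geometrically irreducible. By (A), nonempty open subsets of $V(\U)$ are Zariski dense. If $V$ is defined over $E$, a quantifier-free $E$-formula true of a generic point of $V$ holds on a neighborhood of that point.

\begin{lem}\label{l_core}
Closed definable subsets of $V(\U)$, and hence open ones, are quantifier-free definable, over $E$ if they are $E$-definable.
\end{lem}

\begin{proof}
We may assume that $n\geq1$ and, enlarging $E$, that the closed set $S$ is $E$-definable. Let $a\in S$, let $a'$ have the same quantifier-free type over $E$, and let $N=\bigcap_iN_i$ be a basic neighborhood of $a'$. Let $b$ be a finite tuple from $A(a)$, let $W$ be the smooth part of the locus of $(a,b)$, and let $\varphi_i$ be a quantifier-free $\LC_i(E)$-formula true of $(a,b)$. In $\U^{(i)}$ there is $b_i'$ such that $(a',b'_i)$ has the type of $(a,b)$ over $E$. So the points of $W(\U^{(i)})$ which satisfy $\varphi_i$ and project into $N_i$ form a set with nonempty interior. By (A) and compactness, some embedding $\sigma$ of $A(a)$ has $\sigma a\in N$. Then $\sigma a\in S$ by Lemma \ref{l_ext}(2). As $S$ is closed, $a'\in S$. Thus $S$ is a union of quantifier-free types, and compactness concludes.
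\end{proof}

Let $n\geq1$. A map between open subsets of the $\U$-points of smooth varieties is \emph{regular at a point} if it agrees near that point with a rational map defined there. It is \emph{biregular} there if it also has a regular local inverse. By Zariski density, the germ determines the rational map.

\begin{lem}\label{l_pieces}
Let $f$ be a definable map on an open subset of $V(\U)$, regular at every point. Then its domain is a finite union of quantifier-free definable open sets, on each of which $f$ is given by one rational map.
\end{lem}

\begin{proof}
The Zariski closure of the graph of $f$ has dimension $\dim V$. The graph of the rational map attached to any germ of $f$ is one of its finitely many components. The set of points near which $f$ agrees with a given rational map is open and definable, so Lemma \ref{l_core} applies.
\end{proof}

\begin{defi}
A group is \emph{multi-semialgebraic} if its domain and the graphs of its operations are quantifier-free $\LC$-definable.
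\end{defi}

\begin{rem}
For PRC fields this agrees with the definition by multi-cells in \cite{MOS}. To see this, take a quantifier-free definable subset of an irreducible affine variety $V$, and decompose the sets defining it into cells inside $V$, in each real closure. The cells of dimension $\dim V$ all have the same sequence of zeros and ones, so they intersect in multi-cells. The other cells lie in a proper subvariety, and one continues by induction.
\end{rem}

\section{Generic points of definable groups}\label{SGeneric}

Let $G$ be an $E$-definable group of dimension $d\geq1$. An element of $G$ is \emph{generic} if it has transcendence degree $d$ over $E$. Tetrahedra in $G$ are defined as in Definition \ref{d_tetra}. For a tetrahedron $(g_{ij})$ we write $A_{ij}=A(g_{ij})$ and $A_{ijl}=A(g_{ij},g_{jl})$.

\subsection{The canonical field of a generic point}

\begin{fact}\label{f_conf}
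For every tetrahedron $(g_{ij})$ in $G$ there are a connected algebraic group $H$ over $k$ and a tetrahedron $(h_{ij})$ in $H$ such that $k(g_{ij})^{\alg}=k(h_{ij})^{\alg}$ for all $i\neq j$.
\end{fact}

This is Hrushovski's group configuration theorem \cite[Chapter 5]{Pi96}, applied in the algebraically closed field $\U^{\alg}$ as in \cite{HP}. The theorem gives a homogeneous space for $H$. Both have dimension $d$, so an orbit map is finite and the three points of the space lift to $H$. The finitely many extra parameters can be chosen in $k$, because $k$ has infinite transcendence degree.

With the notation of Section \ref{STetra} we then have $A_{ij}k=K_{ij}$ and $A_{ijl}k=K_{ijl}$.

\begin{defi}
For a generic $z$, write $z=xy$ with $x,y$ independent generics, and put $D(z)=A(z)\cap A(x)A(y)$.
\end{defi}

\begin{lem}\label{l_D}
The field $D(z)$ does not depend on the factorization. The extension $A(z)/D(z)$ is algebraic, $D(z^{-1})=D(z)$, and $D(xy)\subseteq D(x)D(y)$ for independent generics $x,y$. For any tetrahedron in $G$, the smaller field is relatively algebraically closed in the larger in each of the following:
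\begin{enumerate}
\item $D(g_{02})\subseteq A_{01}A_{12}$;
\item $D(g_{01})D(g_{12})\subseteq A_{03}A_{13}A_{23}$;
\item $A_{01}A_{12}\subseteq A_{013}A_{123}$;
\item $A_{01}A_{02}A_{12}\subseteq A_{013}A_{023}A_{123}$.
\end{enumerate}
\end{lem}

\begin{proof}
Two factorizations of $z$ which are independent over $z$ are two faces of a tetrahedron with $g_{01}=z$. By Proposition \ref{p_tetra}(1), both give the field $K^u_{01}\cap\U$. Any two factorizations can be compared with a third. So $D(z)$ is well defined, and $D(g_{ij})k=K^u_{ij}$ in every tetrahedron. The rest follows from Proposition \ref{p_tetra} and the properties of $K^u_{ij}$, by intersecting with $\U$.
\end{proof}

In general $z\notin D(z)$, and an embedding of $D(z)$ need not extend to $A(z)$. Nevertheless such an embedding moves $z$ to a well defined element of $G$.

\begin{prop}\label{p_push}
To each generic $z$ and each embedding $\sigma$ of $D(z)$ one can attach a generic $\sigma_*z\in G$ so that:
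\begin{enumerate}
\item if $z=xy$ with $x,y$ independent generics, and $\tau$ is an embedding of $A(x)A(y)$ extending $\sigma$, then $\sigma_*z=\tau(x)\tau(y)$;
\item $D(\sigma_*z)=\sigma D(z)$;
\item if $x,y$ are independent generics and $\sigma$ is an embedding of $D(x)D(y)$, then $\sigma_*(xy)=(\sigma_*x)(\sigma_*y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $z=xy$ with $x,y$ independent generics.

\begin{claim1} If $\tau$ is an embedding of $A(x)A(y)A(z)$, then $\tau(x)\tau(y)=\tau(z)$.\end{claim1}

\begin{proof}
Take a tetrahedron with $g_{01}=x$ and $g_{12}=y$. By Lemmas \ref{l_D}(4) and \ref{l_ext}(1), $\tau$ extends to $A_{013}A_{023}A_{123}$. It is elementary on each of these three fields, so $\tau(g_{ij})=\tau(g_{i3})\tau(g_{j3})^{-1}$ for $0\leq i<j\leq2$. The claim follows.
\end{proof}

\begin{claim2} Let $\tau$ be an embedding of $A(x)A(y)$ and put $z'=\tau(x)\tau(y)$. Then $z'$ is generic and $D(z')=\tau D(z)$. If $z=x'y'$ with $x,x',z$ independent generics, then some embedding $\tau'$ of $A(x')A(y')$ agrees with $\tau$ on $D(z)$ and satisfies $\tau'(x')\tau'(y')=z'$.\end{claim2}

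\begin{proof}
Take the tetrahedron with $g_{01}=x$, $g_{12}=y$, $g_{03}=x'$ and $g_{32}=y'$. By Lemma \ref{l_D}(3), $\tau$ extends to $A_{013}A_{123}$. It is elementary on both faces, so
\[z'=\tau(x)\tau(g_{13})\tau(y')=\tau(x')\tau(y').\]
This gives $\tau'$. The fields $A(x)A(y)$ and $A(x')A(y')$ are independent over $D(z)$, and $z'$ is algebraic over the image of each. Hence $z'$ is algebraic over $\tau D(z)$. Also $\tau(x),\tau(y)$ are independent generics, so $z'$ is generic and $D(z')=A(z')\cap\tau(A(x)A(y))$. By Lemma \ref{l_D}(1), this field is $\tau D(z)$.
\end{proof}

\begin{claim3} The element $\tau(x)\tau(y)$ depends only on the restriction of $\tau$ to $D(z)$.\end{claim3}

\begin{proof}
Given two embeddings which agree on $D(z)$, use Claim 2 to replace $x,y$ by their images under one of them. We must then show that $\tau(x)\tau(y)=z$ when $\tau$ fixes $D(z)$. The fields $A(x)A(y)$ and $A(z)$ are linearly disjoint over $D(z)$, by Lemma \ref{l_D}(1). So $\tau$ extends to a field embedding of the compositum which fixes $A(z)$. This extension preserves each $\LC_i$, because $\tau$ is elementary in $\U^{(i)}$ and $A(z)$ lies in the definable closure of $D(z)$ there. Now apply Claim 1.
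\end{proof}

Every embedding $\sigma$ of $D(z)$ extends to $A(x)A(y)$, by Lemma \ref{l_D}(1). So we can use (1) as a definition. By Claim 3 it does not depend on the extension. By Claim 2 it does not depend on the factorization, and (2) holds.

For (3), take a tetrahedron with $g_{01}=x$ and $g_{12}=y$, and extend $\sigma$ to $A_{03}A_{13}A_{23}$ using Lemma \ref{l_D}(2). By (1), $\sigma_*g_{ij}=\sigma(g_{i3})\sigma(g_{j3})^{-1}$ for $0\leq i<j\leq2$, which gives (3).
\end{proof}

\subsection{Finitely many coordinates}

A \emph{coordinate system} is an $E$-definable family $(\delta(x))_{x\in G}$ of subsets of $\U$ such that $\delta(x)$ is a finite subset of $D(x)$ for every generic $x$. It is \emph{closed} if the fields $F(x)=E(\delta(x))$ satisfy
\[F(x^{-1})=F(x),\qquad F(xy)\subseteq F(x)F(y)\]
for all independent generics $x,y$. A finite union of coordinate systems is a coordinate system. The proof of (2) below adapts the canonical base argument which makes a pro-definable group in an algebraically closed field pro-algebraic; compare \cite{Pi97}.

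\begin{lem}\label{l_closed}
\begin{enumerate}
\item If $x$ is generic and $u\in D(x)$, then $u\in\delta(x)$ for some coordinate system $\delta$.
\item Every coordinate system $\delta_0$ is contained in a closed one.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $y$ generic over $x$. Then $u$ is algebraic over $E(x)$, and is a rational function of tuples algebraic over $E(y)$ and $E(y^{-1}x)$. Let $\theta(x,u,y)$ express this by explicit equations. Take for $\delta(x')$ the set of $u'$ such that $\theta(x',u',G)$ has dimension $d$.

(2) Let $C,L$ be independent subfields and $u\in CL$. There is a least subfield $L_u\subseteq L$ with $u\in CL_u$. Indeed, if $u\in L(s)$ with $s$ a tuple from $C$, then $L_u$ is generated over $E$ by the field of definition of the locus of $(s,u)$ over $L$. This description shows that $L_u$ is finitely generated and that $u\in L_u(s)$. It also shows that $L_u$ is unchanged if $C$ and $L$ are enlarged to fields which are still independent.

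We may assume that $\delta_0(x^{-1})=\delta_0(x)$. Let $x$ be generic. For independent generics $y,z$ over $x$, we have $\delta_0(yxz)\subseteq D(y)D(x)D(z)$. Let $F(x)$ be the compositum of the fields $L_u$, for all such $y,z$ and all $u\in\delta_0(yxz)$, where $L=A(x)$ and $C=A(y)A(z)$. Then
\[F(x)\subseteq D(x),\qquad F(x^{-1})=F(x),\qquad \delta_0(yxz)\subseteq D(y)F(x)D(z).\]

Let $x',x$ be independent generics. By Lemma \ref{l_ext}, in computing $F(x'x)$ we need only use $y,z$ which are independent generics over $(x',x)$. For these,
\[\delta_0(yx'xz)\subseteq D(yx')F(x)D(z)\subseteq D(y)D(x')F(x)D(z).\]
So $F(x'x)\subseteq D(x')F(x)$, and symmetrically $F(x'x)\subseteq F(x')D(x)$. By the first paragraph, the intersection of these two fields is $F(x')F(x)$. Hence $F(x'x)\subseteq F(x')F(x)$. It follows that
\[\delta_0(x)\subseteq A(x)\cap D(y)F(y^{-1}xz^{-1})D(z)\subseteq A(x)\cap D(y)F(x)D(z)=F(x).\]

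It remains to generate $F(x)$ by a coordinate system. Given $(y,x,z,u)$ as above, write $u=r(s,w)$. Here $s$ is a tuple from $A(y)A(z)$ beginning with $(y,z)$, $w$ is a tuple from $A(x)$ beginning with $x$, and $r$ is a rational function on the product of their loci $S$ and $W$. Then $L_u=E(q(w))$ for a tuple $q$ of rational functions on $W$. Suppose that $s'\in S$ and $w'\in W$ begin with $(y',z')$ and $x'$, where $x',y',z'$ are independent generics. Then $(s',w')$ is generic in $S\times W$, so the field attached to $r(s',w')$ is $E(q(w'))$. By compactness, finitely many patterns $(S,W,r,q)$ account for all $(y,x,z,u)$. For each pattern, consider the $w\in W$ beginning with $x$ such that
\[\{(y,z)\in G^2: r(s,w)\in\delta_0(yxz)\text{ for some }s\in S\text{ beginning with }(y,z)\}\]
has dimension $2d$. Let $\delta(x)$ consist of $\delta_0(x)$ and the entries of $q(w)$ for all these $w$. This is definable, and for generic $x$ it is finite and generates $F(x)$.
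\end{proof}

\begin{prop}\label{p_atlas}
There are finitely many smooth geometrically irreducible affine $E$-varieties $V_a$ of dimension $d$, nonempty quantifier-free $E$-definable open sets $O_a\subseteq V_a(\U)$, and $E$-definable finite-to-one maps $\psi_a:O_a\to G$ such that:
\begin{enumerate}
\item every generic element of $G$ lies in some $\psi_a(O_a)$;
\item if $\psi_a(w_1)\psi_b(w_2)=\psi_c(w_3)$ with $w_1,w_2$ independent generics, then any two of $w_1,w_2,w_3$ generate the same field over $E$, and $\psi_a(\sigma w_1)\psi_b(\sigma w_2)=\psi_c(\sigma w_3)$ for every embedding $\sigma$ of that field;
\item if $\psi_a(w)=\psi_b(w')$ with $w$ generic, then $E(w)=E(w')$, and $\psi_a(\sigma w)=\psi_b(\sigma w')$ for every embedding $\sigma$ of that field.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x=x_1x_2$ with $x_1,x_2$ independent generics. Apply compactness to the quantifier-free type of $A(x_1)A(x_2)$, using Proposition \ref{p_push}(1) and (2). We get tuples $s_l$ from $A(x_l)$ beginning with $x_l$, a tuple $v=r(s_1,s_2)$ from $D(x)$ with $r$ rational, a quantifier-free formula $\xi$ true of $(s_1,s_2)$, and a definable finite-to-one partial map $\eta$, all over $E$, with the following property. Whenever $\xi(s_1',s_2')$ holds, $s_l'$ is algebraic over its initial part $x_l'\in G$, and $x_1'x_2'=\eta(r(s_1',s_2'))$.

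Let $\theta(x',v')$ say that $x'=\eta(v')$, and that the $x_1'$ which occur in such a pair $(s_1',s_2')$ with $r(s_1',s_2')=v'$ form a set of dimension $d$. Then $\theta(x,v)$ holds. If $x'$ is generic and $\theta(x',v')$ holds, then $v'$ is a tuple from $D(x')$, and $\sigma_*x'=\eta(\sigma v')$ for every embedding $\sigma$ of $D(x')$. By compactness, there are finitely many such pairs $(\theta_\nu,\eta_\nu)$ so that every generic $x$ satisfies some $\theta_\nu(x,v)$. We call $(\nu,v)$ a \emph{name} of $x$. Each generic has finitely many names.

Let $x,y$ be independent generics, and let $(\nu_1,v_1),(\nu_2,v_2),(\nu_3,v_3)$ be names of $x,y,xy$. By Proposition \ref{p_push}(3), for every embedding $\sigma$ of $D(x)D(y)$ the terms of the following identity are defined and
\begin{equation}\label{e_names}
\eta_{\nu_1}(\sigma v_1)\,\eta_{\nu_2}(\sigma v_2)=\eta_{\nu_3}(\sigma v_3).
\end{equation}
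By compactness, this follows from a quantifier-free formula true of $v_1,v_2,v_3$ and finitely many elements of $D(x)$ and $D(y)$. By Lemma \ref{l_closed}(1), these elements lie in $\delta(x)$ and $\delta(y)$ for some coordinate system $\delta$. That $\delta(x)$ and $\delta(y)$ contain elements satisfying the formula is a first order condition on $(x,y,v_1,v_2,v_3)$. The types of such tuples form a compact space, so a single $\delta$ works for all of them. Enlarge $\delta$ so that it contains the entries of all names and is closed, and put $F(x)=E(\delta(x))$. Then \eqref{e_names} holds for every embedding of $F(x)F(y)$.

For a generic $x$, let $w$ consist of $v$, for a name $(\nu,v)$ of $x$, followed by an enumeration of $\delta(x)$. Let $V$ be a smooth affine open subset of the locus of $w$. For $w'\in V(\U)$ with initial part $v'$, put $\psi(w')=\eta_\nu(v')$. Let $Y$ be the definable set of those $w'\in V(\U)$ for which $\theta_\nu(\psi(w'),v')$ holds and the rest of $w'$ enumerates $\delta(\psi(w'))$. If $w'\in Y$ is generic, then $\psi(w')$ is generic and $E(w')=F(\psi(w'))$. Let $O$ be the interior of the closure of $Y$. By Lemma \ref{l_core} it is quantifier-free definable and contains the generic points of $Y$. By compactness we can choose finitely many such $(V_a,Y_a,O_a,\psi_a)$ so that the sets $\psi_a(Y_a)$ cover the generics of $G$. This gives (1).

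\begin{claim} For independent generics $w_1\in O_a$ and $w_2\in O_b$, there are $c$ and $w_3\in O_c$ satisfying the conclusion of (2).\end{claim}

\begin{proof}
Each formula in the quantifier-free type of $(w_1,w_2)$ holds on a neighborhood of this pair, and that neighborhood meets $Y_a\times Y_b$. So the type is realized in $Y_a\times Y_b$. As the conclusion is preserved by embeddings, we may assume that $w_1\in Y_a$ and $w_2\in Y_b$. Choose $w_3\in Y_c$ with $\psi_c(w_3)=\psi_a(w_1)\psi_b(w_2)$. The statement about fields holds because $\delta$ is closed, and the statement about embeddings is \eqref{e_names}.
\end{proof}

In particular $\psi_a$ is defined at every generic point of $O_a$. After removing a proper subvariety from $V_a$, it is defined and finite-to-one on all of $O_a$.

We prove (3). Note that $A(w)=A(w')$. Take $u\in O_a$ generic over $w$, and apply the claim to $(w,u)$ and $(w',u)$. This gives $t\in O_c$ and $t'\in O_{c'}$ with $\psi_c(t)=\psi_{c'}(t')$. The field $A(t)=A(t')$ is independent from $A(w)$, and $t'\in E(w',u)\subseteq E(w',w,t)$. By linear disjointness $t'\in E(t)$. Then $w'\in E(t',u)\subseteq E(t,u)=E(w,u)$, and linear disjointness gives $w'\in E(w)$. By symmetry $E(w)=E(w')$. An embedding $\sigma$ of $E(w)$ extends to the regular extension $E(w)A(t)$, and is then elementary on $A(t)$. So
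\[\psi_a(\sigma w)\psi_a(\sigma u)=\psi_c(\sigma t)=\psi_{c'}(\sigma t')=\psi_b(\sigma w')\psi_a(\sigma u),\]
which proves (3). Finally (2) follows from the claim and (3).
\end{proof}

\section{Definable groups in PRC fields}\label{STheorem}

We use Weil's theorem in the following form.

\begin{fact}[{\cite[Section 5.1, Theorem 5]{BLR}}]\label{f_weil}
Let $W$ be a nonempty smooth separated scheme of finite type over a field, not necessarily connected. Let $m:W^2\dashrightarrow W$ be an associative rational map such that $(x,y)\mapsto(x,m(x,y))$ and $(x,y)\mapsto(m(x,y),y)$ are birational. Then $(W,m)$ is birationally isomorphic, over the same field, to an algebraic group.
\end{fact}

\begin{thm}\label{th_main}
Let $M$ be admissible with $n\geq1$, for instance a formally real bounded PRC field, and let $G$ be any group definable in $M$. There are a connected algebraic group $H$ over $M$, quantifier-free definable open sets $O_1,\dots,O_r\subseteq H(M)$, and definable injections $\chi_a:O_a\to G$ whose images cover $G$, such that:
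\begin{enumerate}
\item the $\chi_a$ form an atlas for a Hausdorff group topology on $G$, and $\chi_1$ is a local group isomorphism at $1\in O_1$;
\item the domain of $\chi_b^{-1}\chi_a$ is a finite union of quantifier-free definable open sets, on each of which this map is a left translation of $H$;
\item the domain of $(u,v)\mapsto\chi_c^{-1}(\chi_a(u)\chi_b(v))$ is a finite union of quantifier-free definable open sets, on each of which this map is $(u,v)\mapsto h\,\alpha(u)\,v$, for some $h\in H(M)$ and some automorphism $\alpha$ of $H$ over $M$;
\item there are a definable open normal subgroup $G_1\leq G$ of finite index and a definable map $\phi:G_1\to H(M)$, with fibers of bounded finite size and equal to $\chi_1^{-1}$ near the identity, such that $\phi(g)\phi(g')\phi(gg')^{-1}$ takes finitely many values, all central in $H$.
\end{enumerate}
In particular, $G$ is definably isomorphic to a multi-semialgebraic group.
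\end{thm}

\begin{proof}
Finite groups are covered by taking $H$ trivial. Once the formulas are fixed, the conclusion is a first order property of their parameters. So we may work in $\U$, starting from Proposition \ref{p_atlas}.

\begin{claim1} We may assume that the $\psi_a$ are injective, with disjoint images.\end{claim1}

\begin{proof}
Suppose that generics $w,w'\in O_a$ have the same image and the same quantifier-free type. By Proposition \ref{p_atlas}(3), $w\mapsto w'$ defines an automorphism $\sigma$ of $E(w)$, and all the $\sigma^mw$ lie in one fiber of $\psi_a$. So $\sigma$ has finite order, and $E(w)$ is algebraic over its fixed field. Thus $E(w)$ lies in the definable closure of that field in $\U^{(1)}$, where $\sigma$ is elementary. Hence $w=w'$. By compactness, the generics of $O_a$ are covered by finitely many quantifier-free definable sets on which $\psi_a$ is injective.

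By Proposition \ref{p_atlas}(3) again, for generic $w$ the condition $\psi_a(w)\in\psi_b(O_b)$ depends only on the quantifier-free type of $w$. By compactness it agrees on generics with a quantifier-free formula, so we can remove the overlaps. Finally, a quantifier-free definable set becomes open once a proper subvariety is removed.
\end{proof}

We identify $X=\bigsqcup_aO_a$ with its image in $G$, which contains all generics. By Proposition \ref{p_atlas}(2) and compactness, the maps $xy$ and $x^{-1}y$ are regular at every pair of independent generics. We now follow Pillay's construction of the group topology \cite{Pi88}. There is an $E$-definable open set $Y\subseteq X^2$, containing all such pairs, on which multiplication is regular with values in $X$. Consider the $x\in X$ such that $(h,x)\in Y$ and $(h^{-1},hx)\in Y$ for every $h$ generic over $x$. They form an $E$-definable set containing all generics. Removing the Zariski closure of its complement, we get an open subset $X_0$ of it which still contains all generics.

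\begin{claim2} For $g,g'\in G$, the map $(x,y)\mapsto z=gx^{-1}g'y$ is regular at each point of $X_0^2$ which it sends into $X_0$.\end{claim2}

\begin{proof}
Choose independent generics $h_1,\dots,h_4$ over $g,g',x,y$. The map is the composite of the steps
\begin{gather*}
x_1=h_1x,\qquad y_1=h_2y,\qquad y_2=y_1h_3,\qquad y_3=(h_1g'h_2^{-1})y_2,\\
z_1=x_1^{-1}y_3,\qquad z_2=(h_4g)z_1,\qquad z_3=z_2h_3^{-1},\qquad z=h_4^{-1}z_3.
\end{gather*}
The first two steps and the last are regular by the definition of $X_0$. Each of the others is applied to a pair of independent generics.
\end{proof}

So the maps $x\mapsto gx$ on $X_0$ form an atlas with regular transition maps, in which the group operations are regular. Points are closed, so this group topology is Hausdorff. Finitely many of these charts cover $G$: among $d+1$ independent generics, one is generic over any given element.

In a chart at the identity $e$, multiplication is given by a rational map $m$ on a geometrically irreducible variety. By Zariski density it satisfies the hypotheses of Fact \ref{f_weil}. We get a connected algebraic group $H$ and a birational map $\iota$ to $H$ with $\iota(m(x,y))=\iota(x)\iota(y)$. Choose $y$ near $e$ at which $\iota$ is biregular. The formula $\iota(x)=\iota(m(x,y))\iota(y)^{-1}$ shows that $\iota$ is biregular at $e$. Let $f$ be its local inverse, a local group isomorphism from $H(\U)$ to $G$.

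\begin{claim3} $G$ has a finite atlas of charts $\chi_a$, defined on open subsets $O_a$ of $H(\U)$, such that for each $u\in O_a$ we have $\chi_a(uu')=\chi_a(u)f(u')$ for all $u'$ near $1$.\end{claim3}

\begin{proof}
Let $\psi:O\to G$ be a chart, with $O$ open in an irreducible variety. By Lemma \ref{l_pieces}, after splitting $O$ into finitely many open sets, we may assume that $\psi^{-1}(\psi(w)f(u))$ is given by one rational map $\mu(w,u)$ near $O\times\{1\}$. Fix $w_0\in O$, and let $\beta$ be the inverse of the birational map $\mu(w_0,\cdot)$. The identity $\beta(\mu(w,u))=\beta(w)u$ holds near $(w_0,1)$, hence as an identity of rational maps. Given $w\in O$, choose $u$ near $1$ such that $\beta$ is biregular at $\mu(w,u)$. Since $\mu(\cdot,u)$ is biregular at $w$, the identity shows that $\beta$ is biregular at $w$. So $\beta$ identifies $O$ with an open subset of $H(\U)$, and $\psi\circ\beta^{-1}$ is as required.
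\end{proof}

We add a restriction of $f$ to this atlas as $\chi_1$. This gives (1), and the $O_a$ are quantifier-free definable by Lemma \ref{l_core}. If $\chi_a(u)=\chi_b(v)$, then near $u$ the transition map is left translation by $vu^{-1}$. So (2) follows from Lemma \ref{l_pieces}.

For $g\in G$, the germ of $u\mapsto f^{-1}(gf(u)g^{-1})$ is birational and respects multiplication. It therefore comes from an automorphism $\mathrm{Ad}(g)$ of $H$, and $\mathrm{Ad}$ is a homomorphism. Write $\Inn(v)$ for $t\mapsto vtv^{-1}$. If $\chi_a(u)\chi_b(v)=\chi_c(w)$ and $g=\chi_b(v)$, then for $u',v'$ near $1$,
\[\chi_a(uu')\chi_b(vv')=\chi_c\big(w\cdot\mathrm{Ad}(g)^{-1}(u')\cdot v'\big).\]
So near $(u,v)$ multiplication has the form in (3), with
\[\alpha=\alpha_{b,v}:=\Inn(v)\circ\mathrm{Ad}(\chi_b(v))^{-1}.\]
Lemma \ref{l_pieces} now gives (3). It also shows that $\alpha_{b,v}$ takes finitely many values, each on a definable set.

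\begin{claim4} Item (4) holds.\end{claim4}

\begin{proof}
Let $G_1$ be the set of $g$ with $\mathrm{Ad}(g)\in\Inn(H(\U))$. By the last observation it is a definable normal subgroup of finite index. It is open because $\alpha_{1,v}$ is the identity for $v$ near $1$. For each value $\alpha$ of $\alpha_{b,v}$ which is inner, choose $h_\alpha\in H(\U)$ with $\alpha^{-1}=\Inn(h_\alpha)$, taking $h_{\mathrm{id}}=1$. For $g\in G_1$ write $g=\chi_b(v)$ with $b$ least, and put $\phi(g)=h_\alpha v$, where $\alpha=\alpha_{b,v}$.

Then $\mathrm{Ad}(g)=\Inn(\phi(g))$, so $\phi(g)\phi(g')\phi(gg')^{-1}$ is central. If $g=\chi_a(u)$ and $g'=\chi_b(v)$ are written in this way, then by (3) the coordinate of $gg'$ is $h\,\alpha(u)\,v=hh_\alpha^{-1}u\,\phi(g')$. Hence $\phi(gg')=h'\phi(g)\phi(g')$ with $h'$ in a fixed finite set. The other properties of $\phi$ are clear.
\end{proof}

Finally, remove from $O_a$ the domains of the maps $\chi_b^{-1}\chi_a$ for $b<a$. The disjoint union of the remaining sets is in definable bijection with $G$. By (2) and (3), this set and the graph of its group law are quantifier-free definable. So is the graph of inversion, which is the fiber of the group law over the identity.
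\end{proof}

\subsection{Fields without orders}

\begin{thm}\label{th_pac}
Let $M$ be a bounded PAC field of characteristic zero. Every group $G$ definable in $M$ is definably isomorphic to a finite index subgroup of $H(M)$, for some algebraic group $H$ over $M$, not necessarily connected.
\end{thm}

\begin{proof}
Again we may assume that $G$ is infinite and work in $\U$ with Proposition \ref{p_atlas}. Now the generic points of a geometrically irreducible variety all have the same quantifier-free type. So if $\psi_a(w)=\psi_b(w')$ with $w$ generic, then $w'=\zeta(w)$ for a birational map $\zeta$ over $E$, and $\psi_b\circ\zeta=\psi_a$ at all generic points. Discarding repetitions, we may assume that this happens only for $a=b$. The maps $\zeta$ then form a finite group $Z_a$, whose orbits are the generic fibers of $\psi_a$.

Let $W_a$ be a smooth variety with function field $E(V_a)^{Z_a}$, and put $W=\bigsqcup_aW_a$. For generic $w$, send $\psi_a(w)$ to the image of $w$ in $W_a$. This is a relatively definable injection $\phi$ from the generics of $G$ to $W(\U)$, and its image contains a generic point of each $W_a$. By Proposition \ref{p_atlas}(2), multiplication and the two divisions are given on independent generics by rational maps $V_a\times V_b\dashrightarrow V_c$. Their composites with $V_c\dashrightarrow W_c$ are invariant under $Z_a\times Z_b$, so they descend to $W_a\times W_b$. The resulting law on $W$ satisfies the hypotheses of Fact \ref{f_weil}, as one checks at generic points in the image of $\phi$.

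So we may assume that $W$ is an algebraic group $H$, and that $\phi(xy)=\phi(x)\phi(y)$ for independent generics. For $g\in G$, the element $\phi(gx)\phi(x)^{-1}$ does not depend on the choice of $x$ generic over $g$. This defines a definable homomorphism $G\to H(\U)$, which is injective because $\phi$ is. Its image has dimension $d=\dim H$. In a bounded perfect PAC field, a definable set of dimension $d$ contains no infinite definable family of pairwise disjoint subsets of dimension $d$ \cite{Hr02}. So the image has finite index.
\end{proof}

\subsection{Applying the main theorem: $p$-adic Nash groups}

Over $\Qp$ the central errors in Theorem \ref{th_main}(4) can be removed. They form a bounded cocycle; the connection between such cocycles and model theoretic connected components goes back to \cite{CP} and \cite{GK}. We write $H^2_{cb}$ for second continuous bounded cohomology with real coefficients.

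\begin{fact}\label{f_padic}
\begin{enumerate}
\item For second countable locally compact groups, $H^2_{cb}$ is unchanged on dividing by a closed amenable normal subgroup, and restricts injectively to open subgroups of finite index \cite{Mo01}.
\item $H^2_{cb}(L(\Qp))=0$ for every simply connected semisimple $\Qp$-group $L$ (\cite{BM}; see \cite{Mo24} for all degrees).
\item Let $S$ be an adjoint $\Qp$-simple group. If $S$ is anisotropic, $S(\Qp)$ is compact. Otherwise, let $S^+$ be the image in $S(\Qp)$ of the $\Qp$-points of the simply connected cover. Then $S^+$ is simple, open and of finite index, and it lies in every open noncompact subgroup of $S(\Qp)$ \cite{PR,Pr}.
\item If $G$ is definable over $\Qp$, then $G/G^{00}$ is profinite \cite{JY}.
\end{enumerate}
\end{fact}

\begin{thm}\label{th_padic}
Let $G$ be a group definable in $\Qp$. There are a definable subgroup $G_2\leq G$ of finite index, an algebraic group $H$ over $\Qp$, and a definable homomorphism $G_2\to H(\Qp)$ with finite kernel and open image.
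\end{thm}

\begin{proof}
Take $H,G_1,\phi$ from Theorem \ref{th_main}. The group $G_1$ is second countable, locally compact and totally disconnected. The values of $\gamma(g,g')=\phi(g)\phi(g')\phi(gg')^{-1}$ generate a finitely generated central subgroup $\Gamma$ of $H$. Dividing $H$ by the torsion of $\Gamma$, we may assume that $\Gamma=\mathbb Z^m$. Then $\phi$ still has bounded fibers, and it is a local isomorphism of topological groups at the identity.

\begin{claim} $H^2_{cb}(G_1)=0$.\end{claim}

\begin{proof}
Let $R$ be the largest solvable normal algebraic subgroup of $H$. Then $H/R=\prod_iS_i$, with each $S_i$ adjoint and $\Qp$-simple. As $\Gamma\subseteq R$, the map $\phi$ induces a continuous open homomorphism from $G_1$ onto an open subgroup $P$ of $\prod_iS_i(\Qp)$. Its kernel $B$ maps to the solvable group $R(\Qp)/\Gamma$ with kernel $N=\phi^{-1}(\Gamma)$. For a finite set $\Sigma\subseteq N$, the set $\phi(\Sigma^t)$ lies in a ball of radius $O(t)$ in $\mathbb Z^m$, so $|\Sigma^t|=O(t^m)$. Thus $N$ is amenable, and so is $B$. By Fact \ref{f_padic}(1), it suffices to show that $H^2_{cb}(P)=0$.

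Let $I$ be the set of $i$ such that $S_i$ is isotropic and $S_i^+\subseteq P$. For $i\notin I$, the projection of $P$ to $S_i(\Qp)$ is compact. Otherwise it would contain $S_i^+$, and $P\cap S_i^+$ would be a proper open normal subgroup of the simple group $S_i^+$. Hence $P$ has an open subgroup of finite index which is the product of a compact group and $\prod_{i\in I}S_i^+$. Now apply Fact \ref{f_padic}(1) and (2).
\end{proof}

Choose a compact open subgroup $K\leq G_1$ on which $\phi$ is a continuous homomorphism, and representatives $g_\nu$ for its left cosets. The map $\phi'(g_\nu t)=\phi(g_\nu)\phi(t)$, for $t\in K$, is continuous. It differs from $\phi$ by a function to $\Gamma$ with finite image. Its cocycle is therefore bounded and locally constant, and differs from $\gamma$ by the coboundary of a bounded function. By the claim, there is a bounded $\beta:G_1\to\mathbb R^m$ with
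\[\gamma(g,g')=\beta(g)+\beta(g')-\beta(gg').\]
By telescoping, $\beta$ is the uniform limit of the functions $\beta_t(g)=\frac1t\sum_{l=1}^t\gamma(g^l,g)$, which are definable and have finite image. So $\beta$ extends to $G_1(\U)$ and satisfies the same identity there. Modulo $\mathbb Z^m$ it is a homomorphism to a torus, under which the preimages of closed sets are type-definable over $\Qp$. This homomorphism factors continuously through $G_1/G_1^{00}$. By Fact \ref{f_padic}(4) its image is finite, and its kernel $G_2$ is a $\Qp$-definable subgroup of finite index.

On $G_2$, the value $\beta(g)$ is the point of $\mathbb Z^m$ nearest to $\beta_t(g)$, for a fixed large $t$. So $\beta:G_2\to\Gamma$ is definable with finite image. Then $g\mapsto\phi(g)\beta(g)^{-1}$ is a definable homomorphism with finite kernel. Its image is a definable subgroup of dimension $\dim H$, hence open.
\end{proof}

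\subsection{Additional comments}

\begin{itemize}
\item Bounded PRC fields eliminate imaginaries after naming constants \cite{MonEI}. For them, Theorems \ref{th_main} and \ref{th_pac} therefore apply to interpretable groups. For P$p$C fields we only treat definable groups.

\item Theorem \ref{th_pac} is false in characteristic $p$, even up to finite index. Let $F$ be pseudofinite of characteristic $p$, and let $t:F\to\mathbb Z/p\mathbb Z$ be an additive surjection with kernel $\{x^p-x:x\in F\}$. Consider the definable central extension of $F^2$ by $\mathbb Z/p\mathbb Z$ with cocycle $t(ab')$. Its commutator form $t(ab'-a'b)$ is nondegenerate, so every finite index subgroup has finite center and finite derived subgroup. No such infinite group embeds in an algebraic group: by the chain condition on centralizers, its center would have finite index.

\item The map $\phi$ in Theorem \ref{th_main}(4) cannot in general be made a homomorphism, as the group $[0,1)$ with addition modulo $1$ in $\mathbb R$ shows. It takes the place of the local homomorphism on a generic set in \cite{MOS}. Maps with finite central defect are studied in \cite{FK}.

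\item We have not considered unbounded fields. Nor do we address the question, raised at the end of \cite{MOS}, of finding invariant measures on groups with f-generics.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Ba} E. Barriga, Definably compact groups definable in real closed fields, \emph{Israel J. Math.} 238 (2020), 121--166.

\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{Br} R. Brown, Coproducts of crossed $P$-modules: applications to second homotopy groups and to the homology of groups, \emph{Topology} 23 (1984).

\bibitem{BM} M. Burger and N. Monod, Bounded cohomology of lattices in higher rank Lie groups, \emph{J. Eur. Math. Soc.} 1 (1999).

\bibitem{CH} Z. Chatzidakis and E. Hrushovski, Model theory of difference fields, \emph{Trans. Amer. Math. Soc.} 351 (1999), 2997--3071.

\bibitem{CP} A. Conversano and A. Pillay, Connected components of definable groups and o-minimality I, \emph{Adv. Math.} 231 (2012).

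\bibitem{FK} K. Fujiwara and M. Kapovich, On quasihomomorphisms with noncommutative targets, \emph{Geom. Funct. Anal.} 26 (2016).

\bibitem{GK} J. Gismatullin and K. Krupi\'nski, On model-theoretic connected components in some group extensions, \emph{J. Math. Log.} 15 (2015).

\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Hr02} E. Hrushovski, Pseudo-finite fields and related structures, in \emph{Model theory and applications}, Quad. Mat. 11, 2002.

\bibitem{Hr12} E. Hrushovski, Groupoids, imaginaries and internal covers, \emph{Turkish J. Math.} 36 (2012).

\bibitem{HP} E. Hrushovski and A. Pillay, Groups definable in local fields and pseudo-finite fields, \emph{Israel J. Math.} 85 (1994).

\bibitem{JY} W. Johnson and N. Yao, One-dimensional subgroups and connected components in non-abelian $p$-adic definable groups, \emph{J. Symb. Log.}

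\bibitem{JYe} W. Johnson and J. Ye, A note on geometric theories of fields, \emph{Model Theory} 2 (2023).

\bibitem{Mo01} N. Monod, \emph{Continuous bounded cohomology of locally compact groups}, Lecture Notes in Math. 1758, Springer, 2001.

\bibitem{Mo24} N. Monod, Flatmates and the bounded cohomology of algebraic groups, preprint, 2024.

\bibitem{Mon} S. Montenegro, Pseudo real closed fields, pseudo $p$-adically closed fields and NTP$_2$, \emph{Ann. Pure Appl. Logic} 168 (2017); arXiv:1411.7654.

\bibitem{MonEI} S. Montenegro, Imaginaries in bounded pseudo real closed fields, \emph{Ann. Pure Appl. Logic} 168 (2017); arXiv:1411.7645.

\bibitem{MOS} S. Montenegro, A. Onshuus and P. Simon, Stabilizers, groups with f-generics in NTP$_2$ and PRC fields, arXiv:1610.03150.

\bibitem{MR} S. Montenegro and S. Rideau-Kikuchi, Pseudo $T$-closed fields, arXiv:2304.10433.

\bibitem{Pi88} A. Pillay, On groups and fields definable in o-minimal structures, \emph{J. Pure Appl. Algebra} 53 (1988).

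\bibitem{Pi96} A. Pillay, \emph{Geometric stability theory}, Oxford University Press, 1996.

\bibitem{Pi97} A. Pillay, Some foundational questions concerning differential algebraic groups, \emph{Pacific J. Math.} 179 (1997).

\bibitem{PYZ} A. Pillay, N. Yao and Z. Zhang, On groups definable in $p$-adically closed fields, arXiv:2601.20565.

\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Pr} G. Prasad, Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits, \emph{Bull. Soc. Math. France} 110 (1982).

\bibitem{Wa} P. Z. Wang, On groups and fields interpretable in NTP$_2$ fields, preprint, 2024.

\end{thebibliography}

\end{document}
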